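# The disc and the annulus are the only smooth domains with rational dilation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that rational dilation holds on the closure of a bounded domain in $\mathbb C^n$ with $C^2$ boundary if and only if $n=1$ and the domain is simply or doubly connected. Outside dimension two, the counterexamples need no regularity. Rational dilation fails for a $4\times4$ matrix on every compact plane set whose interior has a component with two or more holes, possibly infinitely many. It fails for $6\times6$ matrices on every compact set with nonempty interior in $\mathbb C^n$, $n\ge3$.

## 1. Introduction

For a compact set $K\subset\mathbb C^n$, let $\operatorname{Rat}(K)$ be the algebra of quotients $P/Q$ of polynomials with $Q$ zero-free on $K$. The set $K$ is a *spectral set* for a commuting tuple $T$ of Hilbert space operators if it contains the joint spectrum of $T$ and
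$$\|\phi(T)\|\le\|\phi\|_K\qquad(\phi\in\operatorname{Rat}(K)).$$
It is a *complete spectral set* if the same inequality holds for matrices over $\operatorname{Rat}(K)$. By Arveson's theorem [5], this is equivalent to the existence of a normal boundary dilation of $T$. *Rational dilation holds on $K$* if $K$ is a complete spectral set for every tuple for which it is a spectral set. The rational dilation problem asks which sets have this property.

### Previous results

Rational dilation holds on the disc (Sz.-Nagy [20]), the annulus (Agler [1]), the bidisc (Andô [4]) and the symmetrized bidisc (Agler–Young [3]). Pal [12] constructed the last of these dilations explicitly.

In the plane, Agler, Harland and Raphael [2] found a counterexample on a triply connected domain by machine computation. Dritschel and McCullough [8] proved failure on all triply connected domains with analytic boundary. Pickering [17] extended this to domains with any finite number $g\ge2$ of holes, provided the Schottky double is hyperelliptic. For $g\ge3$ this hypothesis excludes the generic domain.

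In several variables, failure is known for the tridisc (Parrott [15]), for Euclidean balls (see [11]), and for the unit ball of any norm in dimension at least three (Paulsen [16], Pisier [18, Chapter 3]). It was recently proved for the tetrablock by Mandal and Ray [10], and for the pentablock and hexablock by Pal and Tomar [14].

Failure on the symmetrized polydiscs $\Gamma_n$, $n\ge3$, is asserted in [13] using fundamental operators. The corresponding argument for the tetrablock relied on a condition that Ball and Sau [6] showed is not necessary for dilation.

### New results

Write $\widehat{\mathbb C}$ for the Riemann sphere.

**Theorem A.** *Let $K\subset\mathbb C$ be compact. Suppose its interior has a component $U$ such that $\widehat{\mathbb C}\setminus U$ has at least three components. Then, for almost every $a\in U$, there are a $4\times4$ matrix $T$ with spectrum $\{a\}$ and a function $F\in M_2(\operatorname{Rat}(K))$ such that $K$ is a spectral set for $T$ and $\|F(T)\|>\|F\|_K$.*

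**Theorem B.** *Let $n\ge3$, and let $K\subset\mathbb C^n$ be any compact set with nonempty interior. There is a commuting $n$-tuple $T$ of $6\times6$ matrices that has $K$ as a spectral set and satisfies*
$$\sup\{\|F(T)\|:F\in M_3(\operatorname{Rat}(K)),\ \|F\|_K\le1\}\ge 2/\sqrt3 .$$
*If larger matrices are allowed for $T$ and $F$, the supremum can be made at least $\sqrt n/2$.*

**Theorem C.** *Let $n\ge2$ and let $K\subset\mathbb C^n$ be compact. Suppose $B'\subset K\subset B$ for closed Euclidean balls $B',B$ of positive radius with a common boundary point. Then rational dilation fails on $K$ for a tuple of $3\times3$ matrices.*

Together these solve the problem for smooth domains in all dimensions.

**Corollary D.** *Let $\Omega\subset\mathbb C^n$, $n\geq 1$, be a bounded domain with $C^2$ boundary. Rational dilation holds on $\overline\Omega$ if and only if $n=1$ and $\Omega$ is conformally equivalent to a disc or an annulus.*

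The bidisc and the symmetrized bidisc show that a boundary hypothesis is necessary in dimension two. Theorem B shows that they have no analogue in higher dimensions. In particular, it gives a proof, independent of [13], that rational dilation holds on $\Gamma_n$ exactly when $n\le2$.

Most of the work is in Theorem A. Moving the base point of the Ahlfors map deforms that map in two real directions. A scalar function can use only one direction at a time, whereas a $2\times2$ matrix function can use both. We build a matrix that detects this difference, and show that the difference can vanish only if the domain has a reflection fixing the base point.

## 2. A standard reduction

**Lemma 1.** *Let $T$ be a commuting tuple of matrices with joint spectrum $\{a\}\subset K$. If $\|\phi(T)\|\le\|\phi\|_K$ for all $\phi\in\operatorname{Rat}(K)$ with $\phi(a)=0$, then $K$ is a spectral set for $T$.*

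*Proof.* Let $\|\phi\|_K<1$, and put $c=\phi(a)$ and $\psi=(\phi-c)/(1-\bar c\phi)$. By hypothesis $\psi(T)$ is a contraction. By von Neumann's inequality, so is $\phi(T)=(\psi(T)+c)(I+\bar c\,\psi(T))^{-1}$. ∎

## 3. The first variation of the Ahlfors map

In Sections 3 and 4, $\Omega\subset\mathbb C$ is a bounded domain whose boundary consists of $m$ disjoint analytic Jordan curves. Fix $a\in\Omega$ and $0<d\le\operatorname{dist}(a,\partial\Omega)$. Let $\mathcal O$ be the algebra of functions holomorphic near $\overline\Omega$, and let $\mathcal O_0=\{\phi\in\mathcal O:\phi(a)=0\}$. We identify these functions with their boundary values.

We use the following classical facts about the Szegő kernel $S$ and the Garabedian kernel $L$; see [7, Chapters 7, 11 and 13].

**(K1)** $S(z,b)$ is the reproducing kernel of $H^2(\partial\Omega,|dz|)$, and
$$L(z,b)=\frac1{2\pi(z-b)}+\ell(z,b),\qquad \ell(z,b)=-\ell(b,z).$$
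Near $\overline\Omega\times\Omega$, the function $\ell$ is holomorphic in $(z,b)$ and $S$ is holomorphic in $(z,\bar b)$.

**(K2)** $\overline{S(z,b)}\,|dz|=-iL(z,b)\,dz$ along $\partial\Omega$.

**(K3)** $L(\cdot,b)$ has no zeros in $\overline\Omega\setminus\{b\}$. The *Ahlfors map* $f_b=S(\cdot,b)/L(\cdot,b)$ maps $\Omega$ onto the unit disc with degree $m$, and maps each boundary curve bijectively onto the unit circle. It vanishes at $b$, and $f_b'(b)=2\pi S(b,b)$ is the maximum of $|\phi'(b)|$ over holomorphic maps $\phi$ of $\Omega$ into the disc.

The extremal property and the reproducing property give
$$\frac1{\operatorname{diam}\Omega}\le2\pi S(b,b)\le\frac1{\operatorname{dist}(b,\partial\Omega)},\qquad |S(z,b)|^2\le S(z,z)S(b,b).\tag{1}$$

Put
$$f=f_a,\qquad\gamma=f'(a),\qquad d\mu=\frac{|S(z,a)|^2}{S(a,a)}\,|dz|,$$
$$x(z)=\frac{\partial_bL(z,b)}{L(z,b)}\bigg|_{b=a},\qquad \tilde x(z)=\frac{\partial_{\bar b}S(z,b)}{L(z,b)}\bigg|_{b=a}.$$
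Then $\mu$ is a probability measure on $\partial\Omega$, $\ x-1/(z-a)\in\mathcal O$, and $\tilde x\in\mathcal O_0$. Logarithmic differentiation of (K2) in $b$ gives
$$\tilde x=f\bar x\quad\text{on }\partial\Omega.\tag{2}$$

For $\phi\in\mathcal O$ we have
$$\int\phi\,d\mu=\phi(a),\qquad\int\phi\bar f\,d\mu=\frac{\phi'(a)}\gamma,\qquad\int\phi\bar fx\,d\mu=\frac{\phi''(a)}{2\gamma}.\tag{3}$$
The first identity is the reproducing property. For the others, note that $\ell(b,b)=0$, so $L(\cdot,b)^2$ has principal part $1/(4\pi^2(z-b)^2)$. Thus
$$\int_{\partial\Omega}\phi(z)L(z,b)^2\,dz=\frac{i}{2\pi}\phi'(b).$$
By (K2), $\bar f\,d\mu=\frac{2\pi}{i\gamma}L(z,a)^2\,dz$. The last display and its $b$-derivative, evaluated at $b=a$, give the remaining identities.

We next bound $x$ on $\partial\Omega$ independently of the number and shape of the boundary curves. This is what allows us to treat arbitrary compact sets.

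**Lemma 2.** *Let $G$ be meromorphic near $\overline\Omega$, with a simple pole at $a$ and no other pole. Suppose $G=f\overline G$ on $\partial\Omega$. If $G$ has a zero in $\Omega$, then all its zeros on $\partial\Omega$ are simple.*

*Proof.* Let $N_i$ and $N_\partial$ be the numbers of zeros of $G$ in $\Omega$ and on $\partial\Omega$, with multiplicity. On the boundary, $G^2/f=|G|^2\ge0$. The argument principle for $G^2/f$, with boundary zeros given half weight, yields
$$2N_i+N_\partial=m+2.$$
On each boundary curve, a continuous branch of $f^{-1/2}G$ is real, and it changes sign after one circuit by (K3). So $G$ vanishes on each of the $m$ curves. If $N_i\ge1$, then $N_\partial\le m$, and all these zeros are simple. ∎

**Lemma 3.** *There is an absolute constant $C_0$ such that $|x|\le C_0/d$ on $\partial\Omega$.*

*Proof. Step 1: an interior bound.* Let $H(z,b)=2\pi(z-b)L(z,b)$. By the residue theorem,
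$$L(z,b)^2-\frac1{4\pi^2(z-b)^2}=\frac1{2\pi i}\int_{\partial\Omega}\frac{L(\zeta,b)^2}{\zeta-z}\,d\zeta .$$
By (K2), $\int|L(\zeta,b)|^2|d\zeta|=S(b,b)$. For $z,b$ within distance $d/4$ of $a$, (1) therefore gives
$$|H(z,b)^2-1|\le\frac49,\qquad|S(z,b)|\le\frac2{3\pi d}.$$
We have
$$x=\frac1{z-a}+\frac{\partial_bH(z,a)}{H(z,a)},\qquad\tilde x=\frac{2\pi(z-a)\,\partial_{\bar b}S(z,a)}{H(z,a)}.$$
Cauchy's estimates and the Schwarz lemma now give an absolute constant $C_1$ with
$$|x(c)|+|\tilde x(c)|\le C_1/d,\qquad|f(c)|\le1/8\qquad\text{when }|c-a|=d/8.\tag{4}$$

*Step 2: a family without boundary zeros.* For $c\in\Omega\setminus\{a\}$ put
$$\alpha(c)=\frac{x(c)-f(c)\overline{\tilde x(c)}}{1-|f(c)|^2},\qquad\beta(c)=\frac{\overline{\tilde x(c)}-\overline{f(c)}x(c)}{1-|f(c)|^2}.$$
These numbers are chosen so that both functions
$$h_c=x-\alpha(c)-\beta(c)f,\qquad\tilde h_c=\tilde x-\overline{\alpha(c)}f-\overline{\beta(c)}$$
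vanish at $c$. By (2), $\tilde h_c=f\overline{h_c}$ on $\partial\Omega$.

Suppose $h_c(\zeta)=0$ for some $\zeta\in\partial\Omega$. For every $t\in\mathbb C\setminus\{0\}$, the function $G_t=th_c+\bar t\,\tilde h_c$ satisfies the hypotheses of Lemma 2 and vanishes at $c$ and $\zeta$. The tangential derivative at $\zeta$ of the real function $f^{-1/2}G_t$ is a real-linear map $\mathbb C\to\mathbb R$ of $t$. It therefore vanishes for some $t\ne0$. Then $G_t$ has a multiple zero at $\zeta$, contrary to Lemma 2. Hence $h_c$ has no zeros on $\partial\Omega$.

*Step 3: a winding number.* Fix $\zeta\in\partial\Omega$. By Step 2, the continuous function
$$J(c)=x(\zeta)-\alpha(c)-\beta(c)f(\zeta)$$
has no zeros in $0<|c-a|\le d/8$. Also $(c-a)J(c)\to-1$ as $c\to a$. So $J$ has winding number $-1$ on the circle $|c-a|=d/8$. If $|x(\zeta)|$ exceeded $|\alpha|+|\beta|$ everywhere on this circle, the winding number would be $0$. Hence, by (4),
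$$|x(\zeta)|\le\max_{|c-a|=d/8}\frac{|x(c)|+|\tilde x(c)|}{1-|f(c)|}\le\frac{8C_1}{7d}.\qquad∎$$

## 4. Scalar and matrix functions differ at second order

Put $\kappa=\int x\,d\mu$ and $y=x-\kappa$. By (3), for $\phi\in\mathcal O$,
$$p(\phi):=\frac{\phi'(a)}\gamma=\int\phi\bar f\,d\mu,\qquad q(\phi):=\frac{\frac12\phi''(a)-\kappa\phi'(a)}\gamma=\int\phi\bar fy\,d\mu.\tag{5}$$
For $\varepsilon>0$ define
$$\Theta_\varepsilon(\phi)=\begin{pmatrix}p(\phi)&2\varepsilon q(\phi)\\0&p(\phi)\end{pmatrix}.$$
These maps act entrywise on matrix functions.

For $t\in\mathbb C$, define a meromorphic function $w_t$ and a boundary function $u$ by
$$w_t=ty+\bar t\gamma f,\qquad u=y-\gamma\bar f .$$
Then $\int w_t\,d\mu=0$, and $\operatorname{Im}w_t=\operatorname{Im}(tu)$ on $\partial\Omega$. Let $\sigma_+\ge\sigma_-\ge0$ be the maximum and minimum on $|t|=1$ of the real quadratic form
$$t\longmapsto\int(\operatorname{Im}w_t)^2\,d\mu .$$
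Taking its trace gives
$$\sigma_++\sigma_-=\int|u|^2\,d\mu.\tag{6}$$
By Lemma 3 and (1), there is a constant $M$, depending only on $d$, that bounds $\gamma$, $|\kappa|$, and the boundary values of $|y|$, $|u|$ and $|w_t|$ for $|t|=1$.

**Proposition 4.** *There are $C,\varepsilon_0>0$, depending only on $d$, such that the following hold for $0<\varepsilon<\varepsilon_0$.*

(a) *Every $\phi\in\mathcal O_0$ with $\|\phi\|_{\overline\Omega}\le1$ satisfies*
$$\|\Theta_\varepsilon(\phi)\|\le1+\tfrac12\sigma_+\varepsilon^2+C\varepsilon^3.$$

(b) *Some $\Phi\in M_2(\mathcal O_0)$ with $\|\Phi\|_{\overline\Omega}\le1$ satisfies*
$$\|\Theta_\varepsilon(\Phi)\|\ge1+\tfrac12(\sigma_++\sigma_-)\varepsilon^2-C\varepsilon^3.$$

*Proof.* All implied constants depend only on $d$.

(a) Write $p=p(\phi)$ and $q=q(\phi)$, so that $|q|\le M$. Since $\int\phi\,d\mu=0$, (5) gives
$$p+tq=\int\phi\bar f\,(1+w_t)\,d\mu .$$
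Use the expansion $|1+w|=1+\operatorname{Re}w+\frac12(\operatorname{Im}w)^2+O(|w|^3)$ and maximize over $|t|=\tau$. For small $\tau$ this gives
$$|p|+\tau|q|\le1+\tfrac12\sigma_+\tau^2+O(\tau^3).\tag{7}$$
Now
$$\|\Theta_\varepsilon(\phi)\|=\varepsilon|q|+\sqrt{|p|^2+\varepsilon^2|q|^2}.$$
If $|p|\le\frac12$, this is at most $1$ for small $\varepsilon$. Otherwise it is at most $|p|+(\varepsilon+M\varepsilon^2)|q|$, and (7) with $\tau=\varepsilon+M\varepsilon^2$ proves (a).

(b) By (2), the boundary functions
$$fu=fy-\gamma,\qquad f\bar u=\tilde x-\bar\kappa f-\gamma f^2$$
belong to $\mathcal O_0$. Also $g:=f|y|^2=y(\tilde x-\bar\kappa f)$ belongs to $\mathcal O$. Put $k=g(a)$, so that $|k|\le M^2$, and define on $\partial\Omega$
$$Y=\tfrac12\big(|y|^2-2\gamma fy+\gamma^2+\bar kf-k\bar f\big).$$
Then $Y=O(1)$ and $\operatorname{Re}Y=\frac12|u|^2$. Moreover,
$$2fY=(g-k)-2\gamma f^2y+\gamma^2f+\bar kf^2\in\mathcal O_0 .$$
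Consequently
$$\Psi=f\begin{pmatrix}1-\varepsilon^2Y&\varepsilon\bar u\\-\varepsilon u&1-\varepsilon^2Y\end{pmatrix}\in M_2(\mathcal O_0).$$

At each boundary point, $\Psi$ is a normal matrix with eigenvalues $f\,(1-\varepsilon^2Y\pm i\varepsilon|u|)$. Their squared moduli are $1+O(\varepsilon^3)$, because $2\operatorname{Re}Y=|u|^2$. By the maximum principle, $\|\Psi\|_{\overline\Omega}\le1+O(\varepsilon^3)$.

Let $P=p(\Psi)$, $Q=q(\Psi)$ and $v=\int|u|^2d\mu$. By (5), and since $\int fu\,d\mu=0$,
$$\operatorname{Re}P_{11}=\operatorname{Re}P_{22}=1-\tfrac12v\varepsilon^2,\qquad Q_{12}=\varepsilon\int\bar u\,(u+\gamma\bar f)\,d\mu=\varepsilon v .$$
After a permutation of coordinates, $\Theta_\varepsilon(\Psi)$ is $\begin{pmatrix}P&2\varepsilon Q\\0&P\end{pmatrix}$. Its quadratic form at the unit vector $(e_1\oplus e_2)/\sqrt2$ has real part
$$\operatorname{Re}\big(\tfrac12(P_{11}+P_{22})+\varepsilon Q_{12}\big)=1+\tfrac12v\varepsilon^2 .$$
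Normalizing $\Psi$ and using (6) proves (b). ∎

## 5. Proof of Theorem A

Let $K\subset\mathbb C$ be compact, let $U$ be a component of its interior, and let $a\in U$. Put $d=\operatorname{dist}(a,\partial U)$.

Choose domains $\Omega_j\supset U$, each bounded by finitely many disjoint analytic Jordan curves, such that
$$\partial\Omega_j\cap K=\emptyset,\qquad\overline{\Omega_j}\subset\{z:\operatorname{dist}(z,K)<1/j\}.\tag{8}$$
For example, approximate $\operatorname{dist}(\cdot,K)$ on a large disc by a real polynomial, and take the component containing $U$ of a suitable regular sublevel set.

Apply Sections 3 and 4 to $(\Omega_j,a)$, and mark the resulting objects with the index $j$. The constants $M,C,\varepsilon_0$ do not depend on $j$. After passing to a subsequence,
$$\gamma_j\to\gamma,\qquad\kappa_j\to\kappa,\qquad\sigma_{\pm,j}\to\sigma_\pm,$$
where $\gamma>0$ by (1). In this section $\gamma,\kappa,\sigma_\pm$ denote these limits, and $\Theta_\varepsilon$ is defined using them in the derivative formulas of (5).

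### 5.1. The counterexample

**Proposition 5.** *If $\sigma_->0$, the conclusion of Theorem A holds at $a$.*

*Proof.* Put $N=1+\frac12\sigma_+\varepsilon^2+C\varepsilon^3$ and $\rho=1/(N\gamma)$. Fix $\varepsilon\in(0,\varepsilon_0)$ so small that $2\varepsilon<\rho$ and
$$N':=1+\tfrac12(\sigma_++\sigma_-)\varepsilon^2-C\varepsilon^3>N.$$
Define
$$T=\begin{pmatrix}a&\rho&0&-2\varepsilon\rho\kappa\\0&a&0&2\varepsilon\\0&0&a&\sqrt{\rho^2-4\varepsilon^2}\\0&0&0&a\end{pmatrix}.$$
Then $(T-a)^2=2\varepsilon\rho E_{14}$ and $(T-a)^3=0$, where $E_{ij}$ denotes a matrix unit. Let $V,W:\mathbb C^2\to\mathbb C^4$ be the isometries with columns
$$V=\Big[e_1,\ \rho^{-1}\big(2\varepsilon e_2+\sqrt{\rho^2-4\varepsilon^2}\,e_3\big)\Big],\qquad W=[e_2,\ e_4].$$
For $\phi$ holomorphic near $a$ with $\phi(a)=0$, Taylor's formula gives
$$\phi(T)=N^{-1}V\,\Theta_\varepsilon(\phi)\,W^*.\tag{9}$$

Let $\phi\in\operatorname{Rat}(K)$ vanish at $a$. By (8), $\phi$ is holomorphic near $\overline{\Omega_j}$ for large $j$, and $\limsup_j\|\phi\|_{\overline{\Omega_j}}\le\|\phi\|_K$. Letting $j\to\infty$ in Proposition 4(a) gives $\|\Theta_\varepsilon(\phi)\|\le N\|\phi\|_K$. By (9) and Lemma 1, $K$ is a spectral set for $T$.

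Let $\Phi_j$ be given by Proposition 4(b) on $\Omega_j$. Its first two derivatives at $a$ are bounded independently of $j$, so $\Theta_\varepsilon(\Phi_j)-\Theta_{\varepsilon,j}(\Phi_j)\to0$. By (9),
$$\liminf_j\|\Phi_j(T)\|\ge N'/N>1 .$$
Fix $j$ with $\|\Phi_j(T)\|>1$. By (8), the function equal to $\Phi_j$ on $\Omega_j$ and to $0$ off $\overline{\Omega_j}$ is holomorphic near $K$. It has norm at most $1$ on $K$. By Runge's theorem it is a uniform limit on $K$ of elements of $M_2(\operatorname{Rat}(K))$. Their derivatives at the interior point $a$ converge as well. A sufficiently close approximant $F$ therefore satisfies $\|F(T)\|>\|F\|_K$. ∎

### 5.2. The degenerate case forces a reflection

**Proposition 6.** *If $\sigma_-=0$, then $U$ has an anticonformal involution fixing $a$.*

*Proof.* Choose $|t_j|=1$ attaining $\sigma_{-,j}$, and write $w_j$ for the function $w_{t_j}$ on $\Omega_j$. Then
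$$|w_j|\le M\ \text{ on }\partial\Omega_j,\qquad\int(\operatorname{Im}w_j)^2\,d\mu_j\to0.\tag{10}$$
The holomorphic functions $w_j-t_j/(z-a)$ are uniformly bounded by the maximum principle. The functions $s_j=S_j(\cdot,a)$ are locally uniformly bounded on $U$ by (1). Passing to a subsequence, we obtain limits $w_j\to w$ and $s_j\to s$ on $U$. Here $s$ is holomorphic with $s(a)>0$, and $w$ is meromorphic with a simple pole at $a$ and no other pole.

We will show that $w$ is injective and that its range contains
$$D=\widehat{\mathbb C}\setminus[-M,M].$$

*Step 1: an integral identity.* Let $Z$ be the local inverse of $w$ near $\infty$, with $Z(\infty)=a$. For $|\lambda|>M$, the argument principle shows that $w_j-\lambda$ has exactly one zero $Z_j(\lambda)$ in $\overline{\Omega_j}$, counted with multiplicity. By Hurwitz's theorem, $Z_j(\lambda)\to Z(\lambda)$ for all large $|\lambda|$.

For $b\in U$, consider the measure
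$$d\nu_{j,b}=s_j(z)\overline{S_j(z,b)}\,|dz|\quad\text{on }\partial\Omega_j .$$
It satisfies $\int\psi\,d\nu_{j,b}=s_j(b)\psi(b)$ for $\psi$ holomorphic near $\overline{\Omega_j}$. By Cauchy–Schwarz, (1) and (10), the total variations are bounded in $j$, and $\int|\operatorname{Im}w_j|\,d|\nu_{j,b}|\to0$.

Push these measures forward by $z\mapsto(z,w_j(z))$, and let $\nu_b$ be a weak-$*$ cluster point. By (8) and the last estimate, $\nu_b$ is supported on $K\times[-M,M]$. The measure $\nu_a$ is positive, with mass $s(a)>0$.

Let $\phi\in\operatorname{Rat}(K)$. For large $j$, the function
$$\psi=\frac{\phi-\phi(Z_j(\lambda))}{w_j-\lambda}$$
is holomorphic near $\overline{\Omega_j}$ and vanishes at $a$. Integrating it and passing to the limit gives, for large $|\lambda|$,
$$\int\frac{\phi(z)-\phi(Z(\lambda))}{r-\lambda}\,d\nu_b(z,r)=s(b)\,\frac{\phi(b)-\phi(Z(\lambda))}{w(b)-\lambda}.\tag{11}$$
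The right side is $0$ when $b=a$.

*Step 2: $Z$ extends to a map $D\to U$.* Since $\nu_a$ is positive, $\int(r-\lambda)^{-1}d\nu_a$ has no zeros in $\mathbb C\setminus[-M,M]$, and has a simple zero at $\infty$. Hence
$$E_\phi(\lambda)=\int\frac{\phi(z)}{r-\lambda}\,d\nu_a\Big/\int\frac{1}{r-\lambda}\,d\nu_a$$
is holomorphic on $D$. By (11) with $b=a$, it equals $\phi\circ Z$ near $\infty$.

Taking $\phi(z)=z$ extends $Z$ holomorphically to $D$. For $\zeta\notin K$, the identity $(Z-\zeta)E_{1/(z-\zeta)}=1$ holds near $\infty$, and hence throughout $D$. Therefore $Z(D)\subset K$. The set $Z(D)$ is open and connected and contains $a$, so $Z(D)\subset U$. By the identity theorem, $w\circ Z$ is the identity on $D$.

*Step 3: $w$ is injective.* Let $b\in U\setminus\{a\}$ with $w(b)\in D$. Take $\phi(z)=z$ in (11) and multiply by $w(b)-\lambda$. The resulting identity continues analytically to all finite $\lambda\in D$. At $\lambda=w(b)$ it reads
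$$s(b)\,\big(b-Z(w(b))\big)=0 .$$
The zeros of $s$ are isolated, so $Z\circ w$ is the identity on the open set $w^{-1}(D)$.

If two distinct points of $U$ had the same image under $w$, then disjoint neighbourhoods of them would have images overlapping in a nonempty open set. That set meets $D$, which contradicts the injectivity of $w$ on $w^{-1}(D)$.

Thus $w$ maps $U$ conformally onto a domain containing $D$. Every such domain is invariant under complex conjugation. The map $z\mapsto w^{-1}(\overline{w(z)})$ is the required involution. ∎

### 5.3. Conclusion

Suppose $\widehat{\mathbb C}\setminus U$ has at least three components. Then $U$ has nonabelian fundamental group. Its group of conformal automorphisms is therefore discrete, and hence countable [9, §V.4].

Any two anticonformal involutions of $U$ differ by a conformal automorphism, so there are at most countably many of them. The fixed set of each is the zero set of a nonzero real-analytic function, and has area zero.

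Thus almost every $a\in U$ is fixed by no anticonformal involution. At such a point, Proposition 6 gives $\sigma_->0$, and Proposition 5 applies. This proves Theorem A. ∎

## 6. Proof of Theorem B

We use square-zero tuples of Parrott type [15, 11, 16]. John's ellipsoid and creation operators are familiar from the comparison of minimal and maximal operator space structures [16, 18]. The additional observation here is that the contact points of the ellipsoid assemble scalar functions into the required matrix function on an arbitrary set $K$.

Fix an interior point $a$ of $K$ and integers $1\le k\le m\le n$. Write $\nabla\phi=(\partial_1\phi(a),\dots,\partial_m\phi(a))$, and let
$$\mathcal B=\overline{\{\nabla\phi:\ \phi\in\operatorname{Rat}(K),\ \phi(a)=0,\ \|\phi\|_K\le1\}}\subset\mathbb C^m.$$
This set is convex and balanced. It is compact by Cauchy's estimates, and affine functions show that it is a neighbourhood of $0$.

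By the complex form of John's theorem [21, §15], there is an invertible complex-linear map $A$ such that $A\mathcal B$ lies in the closed Euclidean unit ball, and there are finitely many unit vectors $\xi_j\in A\mathcal B$ and weights $c_j>0$ with
$$\sum_jc_j\,\xi_j\xi_j^*=I_m,\qquad\sum_jc_j=m.\tag{12}$$

For $\xi\in\mathbb C^m$, let $C(\xi):\Lambda^{k-1}\mathbb C^m\to\Lambda^k\mathbb C^m$ be exterior multiplication by $\xi$. It is linear in $\xi$ and satisfies $\|C(\xi)\|\le|\xi|$. On $\Lambda^k\mathbb C^m\oplus\Lambda^{k-1}\mathbb C^m$ define
$$T_l=a_lI+\begin{pmatrix}0&C(A\nabla z_l)\\0&0\end{pmatrix},\qquad l=1,\dots,n,$$
where $z_l$ is the $l$-th coordinate function. These matrices commute, and
$$\phi(T)=\phi(a)I+\begin{pmatrix}0&C(A\nabla\phi)\\0&0\end{pmatrix}.$$
By the choice of $A$ and Lemma 1, $K$ is a spectral set for $T$.

Choose $\phi_j\in\operatorname{Rat}(K)$ with $\phi_j(a)=0$, $\|\phi_j\|_K\le1$, and $A\nabla\phi_j$ arbitrarily close to $\xi_j$. Put
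$$F(z)=C\Big(\sum_jc_j\,\phi_j(z)\,\overline{\xi_j}\Big).$$
For a unit vector $\eta$, Cauchy–Schwarz and (12) give $\sum_jc_j|\langle\overline{\xi_j},\eta\rangle|\le\sqrt m$. Hence $\|F\|_K\le\sqrt m$.

On the other hand, by (12), $\|F(T)\|$ is arbitrarily close to
$$\Big\|\sum_jc_j\,C(\overline{\xi_j})\otimes C(\xi_j)\Big\|=\Big\|\sum_{i=1}^mC(e_i)\otimes C(e_i)\Big\|.$$
In the standard exterior bases, the last operator maps $\sum_{|I|=k-1}e_I\otimes e_I$ to $k\sum_{|J|=k}e_J\otimes e_J$. Its norm is therefore at least
$$k\binom mk^{1/2}\binom m{k-1}^{-1/2}=\sqrt{k(m-k+1)} .$$
Consequently
$$\sup_F\frac{\|F(T)\|}{\|F\|_K}\ge\sqrt{\frac{k(m-k+1)}m}.$$

For $m=3$ and $k=2$, the matrices $T_l$ are $6\times6$, the function $F$ is $3\times3$, and the bound is $2/\sqrt3$. For $m=n$ and $k=\lceil n/2\rceil$, the bound is at least $\sqrt n/2$. If $F$ is rectangular, pad it with zeros. ∎

## 7. Proofs of Theorem C and Corollary D

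**Proof of Theorem C.** We localize the standard $3\times3$ example for the ball at the common boundary point. After a complex affine change of coordinates, $B$ is the unit ball, and $B'$ has centre $(1-r)e_1$ and radius $r\in(0,1]$. For $0<s<1$, put
$$t=1-r+rs,\qquad a=te_1,\qquad\alpha_1=r(1-s^2),\qquad\alpha_2=r\sqrt{1-s^2}.$$
If $\phi\in\operatorname{Rat}(K)$, $\phi(a)=0$ and $\|\phi\|_K\le1$, the Schwarz–Pick lemma on $B'$ [19, §8.1] gives
$$\alpha_1^2|\partial_1\phi(a)|^2+\alpha_2^2|\partial_2\phi(a)|^2\le1.\tag{13}$$
Define commuting $3\times3$ matrices by
$$T_1=tI+\alpha_1E_{12},\qquad T_2=\alpha_2E_{13},\qquad T_l=0\quad(l>2).$$
The left side of (13) is $\|\phi(T)\|^2$. By Lemma 1, $K$ is a spectral set for $T$.

The row
$$F(z)=\Big(\frac{z_1-t}{1-tz_1},\ \frac{\sqrt{1-t^2}\,z_2}{1-tz_1}\Big)$$
consists of two coordinates of an automorphism of $B$, so $\|F\|_K\le1$. Put
$$\theta=\frac{r(1-s^2)}{1-t^2}=\frac{1+s}{1+t}.$$
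Then
$$\|F(T)\|^2=\frac{\alpha_1^2}{(1-t^2)^2}+\frac{\alpha_2^2}{1-t^2}=\theta^2+r\theta .$$
This tends to $1+r>1$ as $s\to1$. ∎

**Proof of Corollary D.** Suppose $n\ge2$. A point of $\overline\Omega$ farthest from the origin lies on the boundary of a ball containing $\overline\Omega$. Since $\partial\Omega$ is $C^2$, there is also an interior tangent ball at that point. So rational dilation fails by Theorem C.

If $n=1$, then $\Omega$ is bounded by finitely many disjoint Jordan curves and is the interior of its closure. If there are at least three curves, rational dilation fails by Theorem A.

If there are one or two curves, a conformal map onto a disc or an annulus extends to a homeomorphism of the closures. By Mergelyan's theorem, it induces a completely isometric isomorphism between the uniform closure of $\operatorname{Rat}(\overline\Omega)$ and the disc or annulus algebra. Contractive unital representations of these two algebras are completely contractive by [20] and [1]. Hence rational dilation holds on $\overline\Omega$. ∎

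**Scope.** Among compact sets with nonempty interior, these results leave two classes unclassified. One consists of subsets of $\mathbb C^2$ not covered by Theorem C, which include the bidisc and the symmetrized bidisc. The other consists of irregular plane sets whose interior components are all simply or doubly connected.
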